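\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\T{\mathbb T}
\newcommand\one{\mathbf 1}
\newcommand\ct{\mathsf t}
\newcommand\cs{\mathsf s}
\newcommand\sa{\mathsf a}
\newcommand\sR{\mathsf R}
\newcommand\sd{\mathsf d}
\newcommand\eps{\varepsilon}
\newcommand\wick[1]{{:}#1{:}}
\newcommand\ow{o_{\rm w}(1)}
\newcommand\fpr{\hfill$\Box$\medskip}

\title{Time evolution for the Hubbard model on the Bethe lattice\\
(Boltzmann approximation and approach to equilibrium)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
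We study the isolated Hubbard model on the homogeneous tree of any fixed degree $q+1\geq3$. The initial state is homogeneous and quasi-free, and may be far from equilibrium. First, we prove that the system thermalizes: at fixed interaction $U$, its state converges as $t\to\infty$ to a KMS state of the interacting dynamics, determined by the initial density and energy (Theorem 1.1). Second, we derive the nonlinear quantum Boltzmann equation, with an error which tends to zero with $U$ uniformly in $t\geq0$ (Theorem 1.2). There is no reservoir, no randomness and no limit of large degree. The assumptions are the following: the initial occupation function is $C^1$ with values in $(0,1)$, and $U$ is nonzero and small, depending on $q$ and on this function.
\end{abstract}

\tableofcontents
\parindent=0pt
\parskip 4pt

\section{Introduction and results.}

We consider interacting fermions on an infinite homogeneous graph. Without interaction, every distribution of the particles among the one-particle energies is stationary. A small interaction $U$ is expected to change this completely. The distribution should follow the quantum Boltzmann equation on the time scale $U^{-2}$, and the state should finally become thermal. Our objective is to prove both statements for the Hubbard model on a homogeneous tree (Bethe lattice).

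The scheme of the proof is taken from the work of Amour and Nourrigat \cite{AN} on an atom coupled to photons. They write an exact differential system for the reduced dynamics. Its main term is the golden rule generator, and its remainders are controlled for all times. The Duhamel formula and the decay of the golden rule semigroup then give an error bound independent of time. The direction which the semigroup leaves invariant is handled separately, by means of a conservation law of the full dynamics.

Here the lattice is its own reservoir, so that the differential system is nonlinear. The reduced quantity is a two-point function, and there are two invariant directions, the density and the energy.

\subsection{Hubbard Hamiltonian (on a tree).}

Let $\T$ be the tree in which every vertex has $q+1$ neighbors, $q\geq2$. The distance is denoted by $|x-y|$, and $o$ is a fixed vertex. Let $\mathfrak A$ be the CAR algebra generated by the $c_{x\sigma}$ ($x\in\T$, $\sigma\in\{\uparrow,\downarrow\}$), and set $n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}$. With $h$ equal to $q^{-1/2}$ times the adjacency matrix, the Hamiltonian and the particle number are the formal sums
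$$H=\sum_{x,y,\sigma}h_{xy}c^*_{x\sigma}c_{y\sigma}+U\sum_xn_{x\uparrow}n_{x\downarrow},\qquad \mathcal N=\sum_{x,\sigma}n_{x\sigma}.$$
The dynamics $\mathcal U_t(A)=e^{itH}Ae^{-itH}$ is a strongly continuous group of automorphisms of $\mathfrak A$ \cite{BR}. An {\it equilibrium state} with parameters $(\alpha,\beta)\in\R^2$ is a state satisfying the KMS condition at the value $1$ for the group generated by $\beta H+\alpha\mathcal N$. For $\beta\neq0$, this means inverse temperature $\beta$ and chemical potential $-\alpha/\beta$.

{\bf One-particle operator.} We recall some standard facts (see \cite{FN}). Set $J(E)=\sqrt{(4-E^2)_+}$ and
$$\mathsf g(z)=\int\frac{J(E)\,dE}{2\pi(z-E)},\qquad \mathsf c_r(z)=\frac{q^{-r/2}z^{r+1}}{1-z^2/q},\qquad \rho(E)=\frac{q(q+1)J(E)}{2\pi((q+1)^2-qE^2)}.$$
Then $\mathsf g(z)+1/\mathsf g(z)=z$ and $\mathsf g(2\cos\theta+i0)=e^{-i\theta}$ for $0\leq\theta\leq\pi$. The spectrum of $h$ is $[-2,2]$. If $|x-y|=r$, one has
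\be\label{spec}(z-h)^{-1}_{xy}=\mathsf c_r(\mathsf g(z)),\qquad f(h)_{xy}=\int f\varphi_r\rho\,dE.\ee
Here $\varphi_0=1$ and, $\nu_r$ being the cardinality of a sphere of radius $r$,
\be\label{sph}\nu_r\varphi_r(2\cos\theta)=q^{r/2}\,\frac{\sin(r+1)\theta-q^{-1}\sin(r-1)\theta}{\sin\theta},\qquad r\geq1.\ee
In particular $\varphi_1(E)=\sqrt qE/(q+1)$, and $|\varphi_r|\leq C(1+r)q^{-r/2}$ on $[-2,2]$.

{\bf Initial states.} For $0\leq f\leq1$, let $\omega_f$ be the gauge invariant quasi-free state with $\omega_f(c^*_{y\sigma}c_{x\sigma'})=\delta_{\sigma\sigma'}f(h)_{xy}$. We study $\omega_t=\omega_{f_0}\circ\mathcal U_t$ under the following hypothesis, which is in force in the whole article.

{\bf Hypothesis (H).} One has $f_0\in C^1([-2,2])$ and $0<f_0<1$.

Set $f_{\alpha\beta}(E)=(1+e^{\alpha+\beta E})^{-1}$. There is a unique $(\alpha_0,\beta_0)$ such that $f_\infty:=f_{\alpha_0\beta_0}$ satisfies
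\be\label{mom}\int f_\infty\rho=\int f_0\rho,\qquad\int Ef_\infty\rho=\int Ef_0\rho.\ee
Indeed, these equations characterize the minimum of the strictly convex and coercive function $\int(\log(1+e^{-\alpha-\beta E})+(\alpha+\beta E)f_0)\rho$.

{\bf Conserved quantities.} Set
$$\mathsf n_x=n_{x\uparrow}+n_{x\downarrow},\qquad \mathsf e_x=\frac12\sum_{y,\sigma}h_{xy}(c^*_{x\sigma}c_{y\sigma}+c^*_{y\sigma}c_{x\sigma})+Un_{x\uparrow}n_{x\downarrow}.$$
The state $\omega_t$ is gauge invariant. It is also invariant under the automorphisms of $\T$, and one of them exchanges $o$ with any given $y$. Hence $\omega_t([\mathsf e_y,\mathsf e_o])=0$ and $\sum_y\omega_t([\mathsf e_y,\mathsf n_o])=\omega_t([\mathsf e_o,\mathcal N])=0$. Thus
\be\label{cons}\omega_t(\mathsf n_o)\ \hbox{ and }\ \omega_t(\mathsf e_o)\ \hbox{ are independent of }t.\ee

\subsection{Statement of results.}

\subsubsection{Approach to equilibrium.}

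\begin{theo}\label{main} Let $q\geq2$ and let $f_0$ satisfy (H). There exist $U_0>0$ and $C>0$ such that the following holds for $0<|U|\leq U_0$.

i) The limit $\omega_\infty(A)=\lim_{t\to+\infty}\omega_t(A)$ exists for every $A\in\mathfrak A$.

ii) The state $\omega_\infty$ is an equilibrium state of the interacting system, with parameters satisfying $|\alpha-\alpha_0|+|\beta-\beta_0|\leq C|U|$. It has the same density and energy per site as $\omega_{f_0}$.

iii) Two functions satisfying (H) and having the same moments (\ref{mom}) lead to the same state $\omega_\infty$, for all small enough $U\neq0$.
\end{theo}

Every $\beta_0\in\R$ occurs, so this is not a high temperature result. The condition $U\neq0$ cannot be dropped, since $\omega_t=\omega_{f_0}$ when $U=0$.

For free fermions, Lanford and Robinson \cite{LR} proved convergence to quasi-free states, which in general are not thermal. In the results on return to equilibrium, such as \cite{BM}, the interaction is localized and the final temperature is the one imposed at infinity. The problem for an interaction acting everywhere is discussed in \cite{JPT,JPS}, where structural results are obtained. For finite systems at high temperature, \cite{PC} proves thermalization under a nondegeneracy assumption on the spectrum. For the Hubbard model in high dimension, thermalization after a sudden change of $U$ was predicted in \cite{MK} and studied numerically in \cite{EKW}. That situation corresponds here to $f_0=f_\infty$. To our knowledge, Theorem \ref{main} is the first proof of convergence to a KMS state, from homogeneous states far from equilibrium, for an isolated interacting quantum lattice system of finite degree.

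\subsubsection{Boltzmann approximation.}

Write $f^j=f(E_j)$ and $\bar f=1-f$, and set
$$\mathcal B(E_1,\dots,E_4)=\sum_{r\geq0}\nu_r\prod_{j=1}^4\varphi_r(E_j).$$
The Boltzmann equation of the model is
\be\label{BE}\partial_\tau f^1=2\pi\int\delta(E_1+E_2-E_3-E_4)\,\mathcal B\,\big(\bar f^1\bar f^2f^3f^4-f^1f^2\bar f^3\bar f^4\big)\prod_{j=2}^4\rho(E_j)\,dE_j.\ee
Its solution with initial value $f_0$ is denoted by $f_\tau$ (see Proposition \ref{flow}).

\begin{theo}\label{kin} Under the same hypotheses, one has for every $A\in\mathfrak A$,
$$\lim_{U\to0}\ \sup_{t\geq0}\ \big|\omega_t(A)-\omega_{f_{U^2t}}(A)\big|=0.$$
\end{theo}

The derivation of the Boltzmann equation for weakly interacting lattice fermions was taken up in \cite{Hu,HL}. Erd\H os, Salmhofer and Yau \cite{ESY} obtain it assuming that the state remains quasi-free in a restricted sense. The works \cite{BCEP,LS} analyze terms of the perturbation series, without a bound on the remainder. For classical waves, the kinetic equation was derived by Deng and Hani \cite{DH}. Theorem \ref{kin} requires no assumption on the evolved state, and it holds for all times. Such uniformity in time is known for linear master equations, see \cite{Me,AN}.

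The proofs use the geometry of the tree in an essential way, and we obtain no result on $\mathbb Z^d$. We also give no rate for the two limits.

\subsection{Exact differential system.}

We set $\lambda=U^2$. The constants $C,c>0$ may depend on $q$ and $f_0$, but not on $U$ or on the time interval. The symbol $o(1)$ refers to $U\to0$, with the same uniformity.

{\bf Kernels.} Let $I=\R$ or $I=(-\infty,T]$. For a function $X$ on $I^2$, and with $u_\pm=\max(\pm u,0)$, set
$$X_t(u)=X(t-u_-,t-u_+),\qquad\|X\|=\int\sup_t|X_t(u)|\,du.$$
Thus $t$ is the later of the two times and $u$ is their difference. We write $\partial X$ for the derivative of $X_t(u)$ in $t$. Kernels are multiplied as integral operators, and $\|XY\|\leq\|X\|\|Y\|$. If $D=i\,d/dt$, then $[D,X]=i\partial X$.

A function $X\in L^1(\R)$ is identified with the {\it stationary} kernel $X(t-s)$, and $\hat X(E)=\int e^{iEu}X(u)du$. Let $\hat g_R(E)=\mathsf g(E+i0)$ and $g_A=g_R^*$. Since $g_R(u)=-i\one_{u>0}\int e^{-iEu}J(E)dE/2\pi$, this function is $O((1+|u|)^{-3/2})$.

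We use the closed time contour of Keldysh \cite{Ke}. Its points are $\ct=(t,\pm)$, $t\in I$. The order $\prec$ runs forward along the branch $+$ and then backward along the branch $-$. The measure is $d\ct=\mp i\,dt$ on the branch $\pm$. A kernel on the contour is {\it causal} if it has the form
$$X(\ct,\cs)=\one_{\ct\succ\cs}X^>(t,s)-\one_{\ct\preceq\cs}X^<(t,s).$$
For $t\neq s$, this says that its value does not depend on the branch of the point with the later time. We set $\|X\|=\|X^>\|+\|X^<\|$ and
$$X_R=-i\one_{t>s}(X^>+X^<),\qquad X_A=i\one_{t<s}(X^>+X^<).$$
Products of causal kernels, with respect to $d\ct$, are causal, and
\be\label{lang}(XY)_R=X_RY_R,\qquad(XY)_A=X_AY_A,\qquad(XY)^<=X_RY^<+X^<Y_A.\ee
We say that $X$ is {\it hermitian} if $X^>$ and $X^<$ are self-adjoint.

Fix $M_0>0$ (it is chosen in Section 4) and a small $\eps_0>0$. For $j=1,2$, let $\mathcal D_j$ be the set of causal kernels $\Delta$ with
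$$\|\Delta_R-g_R\|\leq j\eps_0,\qquad\|\Delta_A-g_A\|\leq j\eps_0,\qquad\|\Delta^<\|\leq jM_0.$$
For $\Delta\in\mathcal D_2$, define the causal kernel $m=m(\Delta)$ by
\be\label{defm}m_{R}=(1-g_R(\Delta_R-g_R))^{-1}g_R,\qquad m^\gtrless=m_R\Delta^\gtrless m_A,\ee
where $m_A$ is defined like $m_R$. These formulas are compatible because $m_R-m_A=m_R(\Delta_R-\Delta_A)m_A$. From $(D-g_R)g_R=1$ one gets
\be\label{dys}Dm=1+\Delta m,\qquad mD=1+m\Delta,\qquad\partial m=-i[\Delta,m].\ee
The functions $m^\gtrless$ are therefore bounded and Lipschitz, uniformly on $\mathcal D_2$.

The spectral radius of $g_R$ in $L^1(\R)$ is $\sup|\hat g_R|=1$. For small $\eps_0$, it follows that $\|m_R^j\|+\|m_A^j\|\leq Cq^{j/9}$. By (\ref{lang}),
\be\label{pow}\|m^j\|+\|m^j\|_\infty\leq Cq^{j/8},\qquad j\geq1.\ee

{\bf Self-energy.} Let $\chi$ be either $\one_{t\geq0}$ or the constant $1$. Set $C_r=\mathsf c_r(m)$ and
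$$S_r(\ct,\cs)=-\chi(t)\chi(s)C_r(\ct,\cs)^2C_r(\cs,\ct),$$
\be\label{S2}\Sigma_2(m)=\sum_{r\geq0}q^{r/2}\Big(\sum_{i+j=r}-\ q^{-1}\sum_{i+j=r-2}\Big)m^{i+1}S_r\,m^{j+1},\ee
where $i,j\geq0$. The series converges geometrically by (\ref{pow}).

To a normally ordered monomial $A$ we associate the Grassmann monomial $A[\ct]$, obtained by replacing $c_{x\sigma}$ by $\psi_{x\sigma}(\ct)$ and $c^*_{x\sigma}$ by $\bar\psi_{x\sigma}(\ct)$. This is extended by linearity. The {\it charge} of $A$ is its number of factors $c$ minus its number of factors $c^*$.

\begin{prop}\label{cav} For small $U$, Section 2.1 defines a causal kernel $\Sigma(\Delta)$, and numbers $\langle F\rangle_\Delta$ for all monomials $F$ in the fields, with the following properties.

i) They are analytic in $\Delta\in\mathcal D_2$ and compatible with restriction to a smaller interval $I$. If $\Delta$ is hermitian, then $\Sigma$ is hermitian, and $\langle A[\ct]\rangle_\Delta$ is real for $A=A^*$.

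ii) On $\mathcal D_1$, the map $\Sigma-\lambda\Sigma_2(m)$ and its Lipschitz constant are $O(|U|^3)$.

iii) On $\mathcal D_1$, the difference between $\langle F\rangle_\Delta$ and the Gaussian expectation of $F$ with covariance $C_{|x-y|}$ is $O(|U|)$, and so is its Lipschitz constant. These bounds depend on $F$, but not on its times.
\end{prop}

A {\it solution} is a hermitian $\Delta\in\mathcal D_1$ such that
\be\label{sol}\Delta=m(\Delta)+\Sigma(\Delta).\ee
Let $m_f$ be the stationary causal kernel with $\hat m_f^<=Jf$ and $\hat m_f^>=J\bar f$. Its retarded part is $g_R$, and $m(m_f)=m_f$ since $|\hat g_R|=1$ on $[-2,2]$. If $\chi=\one_{t\geq0}$, then $m_{f_0}$ is a solution on $(-\infty,0]$.

\begin{prop}\label{ident} Let $\chi=\one_{t\geq0}$ and let $\Delta$ be a solution equal to $m_{f_0}$ on $(-\infty,0]$. Set $v(t)=C_0^<(t,t)$. For all monomials $A$ and $B$, with $A$ of charge $k$, and all $s,t\geq0$ in $I$,
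$$\langle A[t,\pm]\rangle_\Delta=\omega_t(A),\qquad\langle A[t,-]B[s,+]\rangle_\Delta=e^{ikU\int_s^tv}\ \omega_s(\mathcal U_{t-s}(A)B).$$
\end{prop}

These two propositions are proved in Section 2. By (\ref{dys}), a solution satisfies $\partial m=-i[\Sigma,m]$. Hence $\|\partial m\|\leq C\lambda$ and
\be\label{sys}\lambda^{-1}\partial m^<=\Phi(m)+O(|U|),\qquad\Phi(m)=-i[\Sigma_2(m),m]^<.\ee
This is the differential system announced above. Its remainder is bounded uniformly in time.

\subsection{Boltzmann flow: statement of properties.}

With convolution powers, set $\mathsf j=i(g_R-g_A)$, $b=\delta_0-g_R*g_A$ and
$$P_r=q^{r/2}\Big(\sum_{i+j=r}-\ q^{-1}\sum_{i+j=r-2}\Big)g_R^{i+1}*g_A^{j+1},\qquad p_r=\sum_{n\geq1}\mathsf c_{r,n}\sum_{i+j=n-1}g_R^i*g_A^j,$$
where $\mathsf c_r(z)=\sum\mathsf c_{r,n}z^n$. One has $\hat{\mathsf j}=J$. By (\ref{spec}) and (\ref{sph}),
\be\label{shell}\hat P_r=\nu_r\varphi_r,\qquad\hat p_rJ=2\pi\rho\varphi_r,\qquad\hat b=0\qquad\hbox{on }[-2,2].\ee
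Outside $[-2,2]$, the function $\hat b$ is positive, and it tends to $1$ at infinity.

To a function $f$ we associate the following functions of $u$:
$$\hat C_r^<=2\pi\rho\varphi_rf,\qquad\hat C_r^>=2\pi\rho\varphi_r\bar f,\qquad S_r^\gtrless(u)=C_r^\gtrless(u)^2C_r^\lessgtr(-u),$$
$$G^\gtrless=\sum_rP_r*S_r^\gtrless,\qquad\gamma^\pm=\sum_rP_r*\big(\one_{\pm u>0}(S_r^>+S_r^<)\big),\qquad\Gamma=G^>+G^<=\gamma^++\gamma^-.$$
The first line gives the kernels $C_r$ and $S_r$ of $m_f$ when $\chi=1$. Since $\hat P_r$ and $\hat S_r^\gtrless$ are real, ${\rm Re}\,\hat\gamma^\pm=\hat\Gamma/2$. An index $\tau\in[0,\infty]$ means that $f=f_\tau$.

By (\ref{shell}), equation (\ref{BE}) reads $\dot f=\hat G^<\bar f-\hat G^>f$. If $\hat N_\tau=Jf_\tau$, then $b*N_\tau=0$, and for any $\kappa$,
\be\label{eqN}\dot N_\tau=\mathsf j*G^<_\tau-(\Gamma_\tau+\kappa b)*N_\tau.\ee

\begin{prop}\label{flow} i) Equation (\ref{BE}) has a unique global solution in $C([-2,2])$. It conserves the moments (\ref{mom}). For all $\tau\geq0$, one has $c\leq f_\tau\leq1-c$ and $\hat\Gamma_\tau\geq c$ on $[-2,2]$.

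ii) As $\tau\to\infty$, $f_\tau\to f_\infty$ and $\dot f_\tau\to0$ exponentially fast in $L^2(\rho)$. The same holds in $L^1(\R)$ for $N_\tau$, $C^\gtrless_{r,\tau}$, $S^\gtrless_{r,\tau}$, $G^\gtrless_\tau$ and $\gamma^\pm_\tau$.
\end{prop}

For $Y\in L^1(\R)$, let $\delta G^<$ and $\delta\Gamma$ be the first variations induced by $\delta C_r^<=-\delta C_r^>=p_r*Y$. Set
$$K_\tau Y=\mathsf j*\delta G^<_\tau-N_\tau*\delta\Gamma_\tau,\qquad\ell_r(Y)=(p_r*g_R*g_A*Y)(0),\qquad\hat e_r=Jf_\infty\bar f_\infty\varphi_r.$$
If $\hat Y=Jf$, then $\ell_r(Y)=\int f\varphi_r\rho$. Define
\be\label{defL}L_\tau Y=-(\Gamma_\tau+\kappa b)*Y+K_\tau Y-\ell_0(Y)e_0-\ell_1(Y)e_1.\ee
This is the linearized Boltzmann operator, with an added damping outside the band and in the two invariant directions. The added terms will be small on the kernels to which we apply it.

\begin{prop}\label{gap} For $\kappa$ large enough, one has $\hat\Gamma_\infty+\kappa\hat b\geq c$ on $\R$. Moreover, in the operator norm of $L^1(\R)$,
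$$\|e^{\tau L_\infty}\|+\|L_\tau-L_\infty\|\leq Ce^{-c\tau},\qquad\tau\geq0.$$
\end{prop}

These two propositions are proved in Section 3. Theorem \ref{kin} is proved in Section 4 and Theorem \ref{main} in Section 5.

\section{Cavity expansion and consequences.}

Recursions along the branches of a tree are classical. See \cite{AAT,Kl} for one particle in a random potential and \cite{LSS} for quantum spins in equilibrium. We apply this method to an effective action in real time. The basic observation is that a term of degree $n$ is multiplied by about $q^{1-n/2}$ at each generation. Only the quadratic terms can accumulate, and we put them into the covariance. The norms $\|\cdot\|_\sR$, $|\cdot|_\sR$ and the estimates that we use are recalled in Appendix A.

\subsection{Self-energy: proof of Proposition \ref{cav}.}

{\it First step. The Gaussian field.} Set $a=q^{-1/2}m$, so that $C_r=a^rC_0$ and $aC_0a+m=C_0$. Consider the Gaussian Grassmann field, diagonal in spin, with $\E(\psi_x(\ct)\bar\psi_y(\cs))=C_{|x-y|}(\ct,\cs)$. It can be generated from the root $o$. The field $\psi_o$ has covariance $C_0$, and if $y$ is a child of $x$,
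$$\psi_y=a\psi_x+\xi_y,\qquad\bar\psi_y=\bar\psi_xa+\bar\xi_y,$$
where the $\xi_y$ are independent with covariance $m$.

The kernel $a$ has a small spectral radius, but its norm need not be small. Set $\vartheta=q^{-1/3}$. By (\ref{pow}), $\vartheta^{-n}\|a^n\|\to0$ uniformly on $\mathcal D_2$. Fix $n_0$ such that the substitution of $\vartheta^{-n_0}a^{n_0}$ in a field does not increase the norms of Appendix A. For a field $\phi=(\phi_0,\dots,\phi_{n_0-1})$, define
$$\iota\psi=(\vartheta^{-j}a^j\psi)_{0\leq j<n_0},\qquad\sa\phi=\vartheta\,(\phi_1,\dots,\phi_{n_0-1},\vartheta^{-n_0}a^{n_0}\phi_0),$$
and similarly for the barred fields, on which $a$ acts from the right. Then $\sa\iota=\iota a$, and
$$\|F\circ\sa\|_\sR\leq\|F\|_{\vartheta\sR},\qquad|F\circ\sa|_\sR\leq|F|_{\vartheta\sR}.$$
Let $\E_m$ and $\E_C$ be the Gaussian convolutions with the fields $\iota\xi_y$ and $\iota\psi_o$, and set $\wick W=\E_C^{-1}W$. The identity $aC_0a+m=C_0$ gives
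\be\label{OU}(\E_m\wick W)\circ\sa=\wick{W\circ\sa}.\ee

A product of two bounded kernels of finite norm is a Gram kernel, because their rows and columns are bounded in $L^2$. This applies to $m^\gtrless=m_R(\Delta^\gtrless m_A)$ and to the convergent series in $m^j$, $j\geq2$. The covariances of $\E_m$ and $\E_C^{\pm1}$ thus have a determinant bound $\sd$, uniform on $\mathcal D_2$. Fix $\sR\geq1$ with $\vartheta(\sR+\sd)+2\sd+2\leq\sR$.

{\it Second step. The fixed point.} Set $V=U\int\chi\,\bar\phi_{0\uparrow}\phi_{0\uparrow}\bar\phi_{0\downarrow}\phi_{0\downarrow}\,d\ct$ and, ignoring constants,
$$\mathcal M(W)=q\,\E_C\Big[\big(\log\E_me^{\wick W}-\E_m\wick W\big)\circ\sa\Big].$$
By Lemma \ref{tree} and the choice of $\sR$, this map is analytic near $0$ for $\|\cdot\|_\sR$, and it is $O(\|W\|_\sR^2)$. On even series of degree at least $4$, the map $W\mapsto qW\circ\sa$ has norm at most $q\vartheta^4<1$. For small complex $U$, the equation
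\be\label{fix}W=V+qW\circ\sa+\mathcal M_{\geq4}(W)\ee
therefore has a unique small solution, where the index selects the degrees. This solution is $O(|U|)$, and it is analytic in $(U,\Delta)$. If $\chi$ is integrable on $I$, the second part of Lemma \ref{tree} shows that the iterates of (\ref{fix}) are also bounded for $|\cdot|_\sR$. In that case $|W|_\sR<\infty$.

Define $\Sigma$ by $\mathcal M_2(W)(\iota\psi)=\sum_\sigma\bar\psi_\sigma\Sigma\psi_\sigma$. The quadratic part has this form by the gauge and spin symmetries. The substitution $\sa$ puts a factor $m$ on each side, so that $\Sigma$ is a function. By (\ref{OU}) and (\ref{fix}), one has for $\phi=\iota\psi$, up to a constant,
\be\label{cavid}\wick W=\wick V-\bar\psi\Sigma\psi+q\big(\log\E_me^{\wick W}\big)\circ\sa.\ee

{\it Third step. Second order.} One has $W=W_1+O(U^2)$, with $W_1=\sum_{j\geq0}q^jV\circ\sa^j$. By Wick's theorem, the quadratic part of $\frac12\E_C(\wick{W_1}^2)$ has the kernel $U^2\sum_{i,j\geq0}q^{i+j}a^iS_{i+j}a^j$. Since $W_1\circ\sa=q^{-1}(W_1-V)$, the coefficient of $U^2$ in $\Sigma$ is
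$$q\sum_{i,j\geq0}q^{i+j}a^{i+1}S_{i+j}a^{j+1}-q^{-1}\sum_{i,j\geq1}q^{i+j}a^iS_{i+j}a^j=\Sigma_2(m).$$
The Cauchy estimates, in $U$ and then in $\Delta$, give Point ii).

{\it Fourth step. Correlations.} Set $W'=\wick W+(\log\E_me^{\wick W})\circ\sa$ and
$$\mathcal KF=\sum_{p\geq0}\frac1{p!}\E_m^T(F;\wick W;\dots;\wick W)\circ\sa,\qquad\mathcal K_oF=\sum_{p\geq0}\frac1{p!}\E_C^T(F;W';\dots;W')\Big|_{\phi=0},$$
with $p$ copies of $\wick W$ or $W'$. By Lemma \ref{tree}, these maps are bounded for $|\cdot|_\sR$, and they differ by $O(|U|)$ from their terms $p=0$. Also $\mathcal K1=\mathcal K_o1=1$.

Let $\Lambda\ni o$ be a finite subtree, and let $F=\prod_{x\in\Lambda}F_x(\psi_x)$, with the factors in depth-first order. Starting from the leaves, define
$$\tilde F_x=F_x(\phi_0)\prod_{y\in\Lambda,\ y\ {\rm child\ of}\ x}\mathcal K\tilde F_y,\qquad\langle F\rangle_\Delta=\mathcal K_o\tilde F_o.$$
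The result does not change if $\Lambda$ is enlarged. Point iii) follows, and
\be\label{Cn}|\langle F\rangle_\Delta|\leq C^{|\Lambda|}\prod_{x\in\Lambda}|F_x|_\sR.\ee

{\it Fifth step. Causality.} Stop the iteration of (\ref{fix}) and truncate all the series, including the one defining $C_0$. The preceding bounds give the following property.

{\bf (F)} {\it The kernel $\Sigma$ and the numbers $\langle F\rangle_\Delta$ are limits of finite sums of Feynman integrals, uniformly in $\Delta$, $I$, $\chi$ and the external times. In these integrals each line carries $m$, each internal point is integrated with $d\ct$ or $\chi\,d\ct$, and each connected component contains an external point. The finite sums do not depend on $m$, $I$ or $\chi$, and they are invariant under reversal of all lines.}

Each integral converges absolutely, as one sees by choosing a spanning forest. If the point with the latest time is internal, the contributions of its two branches cancel. If it is external, the integrand does not depend on its branch. This proves that $\Sigma$ is causal, and it proves the compatibility with restrictions.

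Finally, let a bar over a point denote the change of branch. Hermiticity means that $m(\ct,\cs)=\overline{m(\bar\cs,\bar\ct)}$. Conjugating an integral, changing all branches and reversing all lines gives the last assertions of Point i).
\fpr

\subsection{The dynamics: proof of Proposition \ref{ident}.}

{\it First step.} We may take $I=(-\infty,T]$. Then $|W|_\sR<\infty$, and in the Banach algebra with the norm $|\cdot|_\sR$,
$$\mathcal KF=\big(\E_m(Fe^{\wick W})\circ\sa\big)\big(\E_m(e^{\wick W})\circ\sa\big)^{-1}.$$
The same holds for $\mathcal K_o$. Let $\Lambda$ be a ball centered at $o$ which contains the sites of $F$ in its interior. Integrating from the boundary to the root and using (\ref{cavid}), one obtains
\be\label{ball}\langle F\rangle=\frac{\E(Fe^{\mathcal A})}{\E(e^{\mathcal A})},\qquad\mathcal A=\sum_{x\in\Lambda\setminus\partial\Lambda}(\wick V-\bar\psi\Sigma\psi)(\psi_x)+\sum_{x\in\partial\Lambda}\wick W(\iota\psi_x).\ee

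For a solution, (\ref{dys}) gives $(D-\Sigma)m=m(D-\Sigma)=1+m^2$. It follows that
$$(D-\Sigma)C_0=1+(q+1)q^{-1/2}C_1,\qquad(D-\Sigma)C_r=q^{-1/2}(C_{r-1}+qC_{r+1})\quad(r\geq1).$$
Thus $C_{|x-y|}$ is an inverse of $D-h-\Sigma$, and the same holds from the right. Integrate $\psi_{x\uparrow}(\ct)$ by parts in (\ref{ball}), and apply $D-h-\Sigma$. The terms containing $\Sigma$ cancel. Inside $\langle\cdot\rangle$, for $t>0$ and $\ct$ distinct from the other points, one gets
\be\label{eom}i\partial_t\psi_{x\uparrow}=(h\psi_\uparrow)_x+U(\bar\psi_{x\downarrow}\psi_{x\downarrow}-v(t))\psi_{x\uparrow}.\ee
The other fields satisfy the corresponding equations. These are the Heisenberg equations of $H_t=H-Uv(t)\mathcal N$.

{\it Second step.} The functions $C_r^\gtrless$ are continuous, and $C_r^>(t,t)+C_r^<(t,t)=\delta_{r0}$. Let $\cs\prec\ct$ tend to $\ct$ in a product containing $A[\ct]B[\cs]$. Each contraction between these two factors tends to its value at equal points, plus $\delta_{xy}\delta_{\sigma\sigma'}$ if it joins a $\psi_{x\sigma}$ of $A$ to a $\bar\psi_{y\sigma'}$ of $B$. This is the rule for the normal ordering of $AB$. Hence $A[\ct]B[\cs]$ is replaced in the limit by $(AB)[\ct]$.

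Now separate the fields of $A[t,-]$ slightly along the contour, translate them together using (\ref{eom}), and let them merge again. If $F=1$ or $F=B[s,+]$, the linear forms $\mu_t(A)=\langle A[t,-]F\rangle$ satisfy, in integral form,
\be\label{hier}\frac d{dt}\mu_t(A)=\mu_t(i[H_t,A]),\qquad0\leq t\leq T.\ee

{\it Third step.} Say that a normally ordered monomial has size $n$ if it is supported in a subtree with $n$ sites containing $o$. By (\ref{Cn}), $|\mu_t(A)|\leq C_FC^n$ for such a monomial. Moreover, $[H_t,A]$ is a combination of monomials of size $n+1$, and the sum of the moduli of the coefficients is at most $Cn$.

Consider two solutions of (\ref{hier}) with this bound, equal at time $t_0$. After $j$ iterations, their difference is at most
$$2C_F\,C^{n+j}\,(C|t-t_0|)^j\,\frac{n(n+1)\cdots(n+j-1)}{j!}.$$
This tends to zero if $|t-t_0|$ is less than a constant independent of $n$. The two solutions therefore agree on $[0,T]$.

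For $F=1$, restriction to $(-\infty,0]$ shows that $\mu_0=\omega_{f_0}$. Since $H_t$ and $H$ act in the same way on observables of charge $0$, the first identity follows. For $F=B[s,+]$, restriction to $(-\infty,s]$ and the second step give $\mu_s(A)=\omega_s(AB)$. The second identity follows.
\fpr

\subsection{Thermal symmetry.}

A stationary causal kernel is {\it thermal}, with parameters $(\alpha,\beta)$, if $\hat X^>=e^{\alpha+\beta E}\hat X^<$. Let $A\mapsto A^T$ be the linear anti-automorphism of $\mathfrak A$ exchanging $c_{x\sigma}$ and $c^*_{x\sigma}$. The next lemma expresses a known symmetry of the Keldysh action in equilibrium (see \cite{Sie}).

\begin{lemm}\label{therm} Let $I=\R$ and $\chi=1$, and let $\Delta\in\mathcal D_1$ be thermal. Then $m$ and $\Sigma$ are thermal. Set $F_{A,B}(t)=\langle A[t,-]B[0,+]\rangle_\Delta$, where $A$ and $B$ have charges $k$ and $-k$. Then the Fourier transform of $t\mapsto F_{A^T,B^T}(-t)$ is the distribution $e^{-\alpha k-\beta E}\hat F_{A,B}(E)$.
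\end{lemm}

{\it Proof of Lemma \ref{therm}.} The kernel $m$ is thermal by (\ref{defm}). Write it as a matrix indexed by the branches, with $m_{-+}=m^>$ and $m_{+-}=-m^<$. By (F), it suffices to treat a finite sum of Feynman integrals. Such a sum is continuous in the four entries for the norm of $L^1\cap L^\infty$, the value at equal points being kept fixed. After convolving the two off-diagonal entries with a Fej\'er kernel, we may assume that their Fourier transforms have compact support. We compare two changes of variables.

The first one is $\psi(t,\pm)\to\bar\psi(-t,\pm)$, $\bar\psi(t,\pm)\to-\psi(-t,\pm)$. It preserves the vertices and reverses the lines. It exchanges $m_{-+}$ and $m_{+-}$, and it fixes the diagonal entries. It changes $A[t,-]$ into $(-1)^{k(k-1)/2}A^T[-t,-]$. Hence it changes $A[t,-]B[0,+]$ into $(-1)^kA^T[-t,-]B^T[0,+]$.

The second one is $\psi(t,-)\to w\psi(t+\zeta,-)$, $\bar\psi(t,-)\to w^{-1}\bar\psi(t+\zeta,-)$, with $w\neq0$. It preserves the vertices and the diagonal entries. It changes the other entries into $wm_{-+}(\cdot+\zeta)$ and $w^{-1}m_{+-}(\cdot-\zeta)$. It multiplies $\hat\Sigma_{-+}$ by $we^{-iE\zeta}$ and $\hat F_{A,B}$ by $w^ke^{-iE\zeta}$. These identities extend analytically to all complex $\zeta$.

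For $\zeta=-i\beta$ and $w=-e^{-\alpha}$, the two transformed matrices are equal, because $m$ is thermal. Equating the two expressions for $\Sigma_{-+}$, and then those for $F_{A,B}$, proves the lemma.
\fpr

\section{Properties of the Boltzmann flow.}

\subsection{The collision kernel.}

\begin{lemm}\label{coer} i) One has $c\leq\mathcal B\leq C$ on $[-2,2]^4$.

ii) For $\xi\in L^2(\rho)$, let $d(\xi)$ be the distance of $\xi$ to the affine functions. Then
$$\mathcal E(\xi):=\int\delta(E_1+E_2-E_3-E_4)\,|\xi^1+\xi^2-\xi^3-\xi^4|^2\prod_{j=1}^4\rho(E_j)\,dE_j\geq c\,d(\xi)^2.$$
\end{lemm}

{\it Proof of Lemma \ref{coer}. Point i)} The series defining $\mathcal B$ converges uniformly, so $\mathcal B$ is continuous. By (\ref{spec}), the matrix $\varphi_{|x-y|}(E)$ is nonnegative definite. So is the entrywise product $\varphi_{|x-y|}(E_1)\varphi_{|x-y|}(E_2)$. This product equals $F_{12}(h)$, where $F_{12}=\sum_r\nu_r\varphi_r(E_1)\varphi_r(E_2)\varphi_r$. The function $F_{12}$ is analytic near $[-2,2]$ and nonnegative on this interval, and $\int F_{12}\rho=1$. It is thus positive almost everywhere, and $\mathcal B=\int F_{12}F_{34}\rho>0$.

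{\it Point ii)} The operator associated with $\mathcal E$ is the multiplication by $4\rho*\rho*\rho$, which is positive on $[-2,2]$, plus an integral operator with a continuous kernel. So $0$ is not in its essential spectrum, and its null vectors are continuous. Taking $E_3=E_4$, one sees that they satisfy Jensen's equation. They are therefore affine.
\fpr

\subsection{Large time limit: proof of Proposition \ref{flow}.}

{\it Point i)} If $0\leq f\leq1$, then $0\leq\hat G^\gtrless\leq C$ on $[-2,2]$. The solution is therefore global. Set $F_\tau=\min(f_\tau,\bar f_\tau)$. By Lemma \ref{coer},
\be\label{spread}F_{\tau+s}\geq e^{-Cs}F_\tau,\qquad F_{\tau+1}\geq c\,(\rho F_\tau)*(\rho F_\tau)*(\rho F_\tau)^\vee,\ee
where $X^\vee(E)=X(-E)$. The symmetry of $\mathcal B$ gives the conservation of the moments. It also shows that the entropy $-\int(f\log f+\bar f\log\bar f)\rho$ is nondecreasing.

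Since the entropy is bounded below, there is $\eta>0$ with the following property. For every $\tau$, one has $F_\tau\geq\eta$ on a subset $\Omega$ of $[-2+\eta,2-\eta]$ of measure at least $\eta$. For small $l$, some interval $I_0$ of length $l$ satisfies $|\Omega\cap I_0|\geq\eta l/5$. Let $\mu_0$ be the uniform probability density on $\Omega\cap I_0$, and let $\mu=\mu_0*\mu_0^\vee$.

Take for a moment $l$ as the unit of length. Then $\mu$ is supported in $[-1,1]$ and bounded by $5/\eta$. Consequently $\hat\mu\geq0$, $\int\hat\mu\leq C$ and $1-\hat\mu(p)\geq c\min(1,p^2)$, with constants depending only on $\eta$. It follows that, for $|x|\leq1$,
$$\mu^{*n}(0)=\max\mu^{*n}\geq\frac1{2n},\qquad\mu^{*n}(0)-\mu^{*n}(x)\leq\int\hat\mu^n\min(2,p^2)\,dp\leq Cn^{-3/2}.$$
Thus $\mu^{*n}\geq1/(4n)$ on $[-1,1]$ for some $n=n(\eta)$.

Return to the original unit, and choose $l$ with $(n+1)l\leq\eta/2$. The densities $\mu^{*j}*\mu_0$, $j\leq n$, are supported in a region where $\rho\geq c$. By (\ref{spread}) and induction, $F_{\tau+j}\geq c\,\mu^{*j}*\mu_0$ for $j\leq n$. Hence $F_{\tau+n}\geq c$ on $I_0$. Each further use of (\ref{spread}) extends such a bound by $l/2$ on both sides, within $[-2,2]$. The number of steps and the constants do not depend on $\tau$. So $F_\tau\geq c$ for large $\tau$, and for all $\tau$ by (H) and (\ref{spread}). The bound on $\hat\Gamma_\tau$ follows.

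{\it Point ii)} Set $\xi=\log(f/\bar f)$ and $\mathcal H=\int(f\log(f/f_\infty)+\bar f\log(\bar f/\bar f_\infty))\rho$. Symmetrizing the four variables and using Point i) and Lemma \ref{coer}, one gets
$$-\dot{\mathcal H}\geq c\,\mathcal E(\xi)\geq c\,d(\xi)^2.$$
The function $f-f_\infty$ is orthogonal to the affine functions. By convexity,
$$2\|f-f_\infty\|_{L^2(\rho)}^2\leq\mathcal H\leq\int(f-f_\infty)\xi\rho\leq\|f-f_\infty\|_{L^2(\rho)}\,d(\xi).$$
Thus $\mathcal H\leq d(\xi)^2/2$, and $\mathcal H$ decreases exponentially.

By Plancherel's theorem, $f\mapsto C_r^\gtrless$ is Lipschitz from $L^2(\rho)$ to $L^2\cap L^\infty$, with constant $C(1+r)q^{-r/2}$. On the set $0\leq f\leq1$, the map $f\mapsto S_r^\gtrless\in L^1$ therefore has Lipschitz constant $C(1+r)^3q^{-3r/2}$. This proves the assertions on $\dot f$, $S_r^\gtrless$, $G^\gtrless$ and $\gamma^\pm$.

Since $\hat\Gamma_\infty$ is bounded, continuous and positive on $[-2,2]$, one has $\hat\Gamma_\infty+\kappa\hat b\geq c$ for large $\kappa$. By Wiener's lemma, convolution by $-(\Gamma_\infty+\kappa b)$ generates an exponentially decaying semigroup on $L^1$. Moreover $N_0\in L^1$, because $f_0$ extends to a function in $C^1_c(\R)$. The assertion on $N_\tau$ follows from (\ref{eqN}) and Gronwall's lemma. Finally, $C_{r,\tau}^<=p_r*N_\tau$ and $C_{r,\tau}^>=p_r*(\mathsf j-N_\tau)$.
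\fpr

\subsection{Exponential decay: proof of Proposition \ref{gap}.}

The choice of $\kappa$ and the bound on $L_\tau-L_\infty$ come from Section 3.2. The operator $K_\infty$ is a norm convergent series. Each of its terms contains a multiplication by a function vanishing at infinity, followed by a convolution with an integrable function. Hence $K_\infty$ is compact on $L^1$, and the spectrum of $L_\infty$ in $\{{\rm Re}\,z\geq0\}$ consists of eigenvalues.

Suppose that $L_\infty Y=zY$ with $Y\neq0$ and ${\rm Re}\,z\geq0$. The Fourier transforms of $K_\infty Y$ and $e_r$ contain the factor $J$. Dividing by $z+\hat\Gamma_\infty+\kappa\hat b$, one finds $\hat Y=Jf_\infty\bar f_\infty\xi$ with $\xi$ continuous. On such functions, the first two terms of (\ref{defL}) are the linearization of (\ref{BE}). Take the scalar product with $\xi$ for the measure $(\rho/J)\,dE$ and symmetrize. This gives
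$$z\int f_\infty\bar f_\infty|\xi|^2\rho=-\mathcal E'(\xi)-\sum_{r=0,1}\Big|\int f_\infty\bar f_\infty\,\xi\varphi_r\rho\Big|^2,$$
where $\mathcal E'$ is $\mathcal E$ with the additional positive weight $\frac\pi2\mathcal Bf_\infty^1f_\infty^2\bar f_\infty^3\bar f_\infty^4$. The right hand side must vanish. So $\xi$ is affine and orthogonal to the affine functions, that is, $\xi=0$. This is a contradiction. The spectrum of the bounded operator $L_\infty$ thus lies in $\{{\rm Re}\,z<0\}$.
\fpr

\section{Boltzmann approximation (uniformly in time).}

We treat two cases together, each with a reference kernel $\bar m$.

{\bf Case (T).} Here $I=(-\infty,T]$ and $\chi=\one_{t\geq0}$. We set $\bar m^<_t=N_{\lambda t}$ and $\bar m_t^>=\mathsf j-N_{\lambda t}$. For $\tau<0$, we agree that $N_\tau=N_0$ and that $S_{r,\tau}$, $\gamma_\tau^\pm$ and $K_\tau$ vanish.

{\bf Case (E).} Here $I=\R$, $\chi=1$ and $\bar m=m_{f_\infty}$. Every index $\tau$ on $N$, $S_r$, $\gamma^\pm$, $K$ and $L$ is replaced by $\infty$.

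We choose $M_0=1+\int\sup_\tau|N_\tau(u)|du$, which is finite because $\int\|\dot N_\tau\|_1d\tau<\infty$. Let $\Phi'$ be the derivative of $\Phi$ at $\bar m$ with respect to $m^<$, at fixed $m_R$ and $m_A$.

Let $m$ and $m'$ be hermitian, each equal to $\bar m$ or of the form $m(\Delta)$, and within a small distance $\eps$ of $\bar m$. Since they are Lipschitz in $u$, their distance to $\bar m$ in $L^\infty$ is at most $C\sqrt\eps$. In the pointwise products defining $S_r$, estimate one factor with $\|\cdot\|$ and the two others in $L^\infty$. Summing the series (\ref{S2}), one obtains
\be\label{quad}\|\Phi(m)-\Phi(m')-\Phi'(m^<-m'^<)\|\leq C\sqrt\eps\,\|m-m'\|+C\|m_R-m'_R\|.\ee

\subsection{Slowly varying kernels.}

The function $\chi$ jumps at $t=0$, so we measure errors in a weaker norm. Set
$$\|X\|_{\rm w}=\inf_{X=X'+X''}\Big(\|X'\|+\lambda\iint|X''|\Big),\qquad\|X\|_{\rm s}=\|X\|+\lambda^{-1}\|\partial X\|_{\rm w},$$
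where $X''$ may be a measure in the second formula. Both $\|XY\|_{\rm w}$ and $\|YX\|_{\rm w}$ are at most $\|X\|_{\rm w}\|Y\|$. We write $\ow$ for a kernel which is $o(1)$ for $\|\cdot\|_{\rm w}$. When necessary, a kernel is extended to $t>T$ by $X_t=X_T$.

A family of kernels depending on $\lambda$ is {\it slow} if $\|X\|_{\rm s}\leq C$. It is {\it tight} if, in addition, $\|\one_{|u|>R}X\|\to0$ as $R\to\infty$, uniformly in $\lambda$. If $\tau\mapsto x_\tau\in L^1$ has bounded variation, then $X_t=x_{\lambda t}$ is tight.

\begin{lemm}\label{freeze} If $X$ is tight and $Y$ is slow, then
$$(XY)_t(u)=(X_{t-u_-}*Y_t)(u)+\ow,\qquad(YX)_t(u)=(X_{t-u_+}*Y_t)(u)+\ow.$$
If moreover $X$ is stationary or $Y$ is tight, both products equal $X_t*Y_t+\ow$. The main terms are slow, and they are tight if $Y$ is tight.
\end{lemm}

{\it Proof of Lemma \ref{freeze}.} One has $(XY)_t(u)=\int X_{t'}(v)Y_{t''}(u-v)dv$. Here $t'$ and $t''$ differ from $t-u_-$ and $t$ by shifts which are independent of $t$ and at most $|v|$. The region $|v|>R$ contributes at most $\|\one_{|v|>R}X\|\|Y\|$. In the region $|v|\leq R$, removing the shifts costs at most $C\lambda R\|X\|_{\rm s}\|Y\|_{\rm s}$ for $\|\cdot\|_{\rm w}$. Let $\lambda\to0$ and then $R\to\infty$. The product $YX$ is similar. If $Y$ is tight, one may also restrict to $|u|\leq R$ and remove the shifts $u_\pm$. The last assertion follows from the Leibniz rule.
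\fpr

\begin{prop}\label{lin} i) One has $\Phi(\bar m)=\lambda^{-1}\partial\bar m^<+\ow$.

ii) One has $(\Sigma_2(\bar m)_R)_t=\varsigma_{\lambda t}+\ow$. Here $\tau\mapsto\varsigma_\tau\in L^1(\R_+)$ has bounded variation, and $\hat\varsigma_\tau(\pm2)=-i\hat\gamma^+_\tau(\pm2)$.

iii) Uniformly for $\|Y\|_{\rm s}\leq1$, and with $\tau=\lambda t$,
$$(\Phi'Y)_t(u)=-\big((\gamma^+_{\tau-\lambda u_-}+\gamma^-_{\tau-\lambda u_+})*Y_t\big)(u)+(K_\tau Y_t)(u)+\ow.$$
\end{prop}

{\it Proof of Proposition \ref{lin}.} All the series converge uniformly, so we argue term by term. We have $\bar m_R=g_R$. By (\ref{lang}) and Lemma \ref{freeze}, $(C_r^<)_t=p_r*N_{\lambda t}+\ow$, and similarly for $C_r^>$. The factor $\chi(t-u_-)\chi(t-u_+)$ differs from $\chi(t)$ only for $0\leq t\leq|u|$. On a tight kernel this difference is $\ow$. Hence $(S_r^\gtrless)_t=S_{r,\lambda t}^\gtrless+\ow$.

Taking the retarded part of (\ref{S2}) gives Point ii), because $\hat g_R(\pm2)=\hat g_A(\pm2)$.

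Next, $[\Sigma_2(m),m]$ is the series (\ref{S2}) with $S_r$ replaced by $X=[S_r,m]$. When $m_R=g_R$ and $m_A=g_A$, formula (\ref{lang}) gives
$$(m^iXm^j)^<=g_R^iX^<g_A^j+g_R^iX_R(m^j)^<+(m^i)^<X_Ag_A^j,$$
$$X^<=S_{r,R}\,m^<-m^<S_{r,A}+S_r^<g_A-g_RS_r^<,\qquad X_R=[S_{r,R},g_R].$$
Since $g_R$ and $g_A$ are stationary, Lemma \ref{freeze} shows that $X_R$ and $X_A$ are $\ow$ at $\bar m$. Applied to the remaining term, it gives the right hand side of (\ref{eqN}). This is Point i).

For Point iii), differentiate the last two formulas in the direction $Y$. The variation of $C_r^<$ is $p_r*Y_t+\ow$. The $f_\tau$ form a relatively compact subset of $L^2(\rho)$, so $C^\gtrless_{r,\tau}(u)\to0$ as $|u|\to\infty$, uniformly in $\tau$. The variation of $S_r$ is therefore tight, up to $\ow$. Its contribution through $X^<$ is $K_\tau Y_t$. The terms containing $X_R$, $X_A$ or their variations are $\ow$. There remains $S_{r,R}Y-YS_{r,A}$, which gives the terms with $\gamma^\pm$ by Lemma \ref{freeze}.
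\fpr

\subsection{The retarded kernel.}

For $\Delta\in\mathcal D_1$, let $Z(\Delta)$ be the locally bounded kernel, supported in $\{t>s\}$, which solves the Volterra equation
$$(D-\Sigma(\Delta)_R-Z)Z=1.$$
It is unique, and its existence is part of the next proof. If $\Delta$ is a solution, then $Z=m_R$.

\begin{prop}\label{ret} There is $\eps_1>0$ such that $\|m(\Delta)-\bar m\|\leq\eps_1$ implies $\|Z(\Delta)-g_R\|\leq C|U|$, for small $U$. In Case (E), two such kernels satisfy
$$\|Z(\Delta)-Z(\Delta')\|\leq C|U|\,\|\Delta-\Delta'\|.$$
\end{prop}

{\it Proof of Proposition \ref{ret}.} Let $R_\zeta$ be the retarded inverse of $D-\zeta-\Sigma_R$. On bounded time intervals it is entire in $\zeta$. The even moments of $J/2\pi$ are the Catalan numbers, so that
\be\label{Zrep}Z=\frac1{2\pi}\int_{-2}^2\sqrt{4-\zeta^2}\,R_\zeta\,d\zeta\ee
solves $Z=R_0(1+Z^2)$. We move the path to the lower half of the circle $|\zeta|=2$. With $\eta=|{\rm Im}\,\zeta|$, one has $|4-\zeta^2|=4\eta$ on this path. We claim that
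\be\label{res}\|R_\zeta\chi\|\leq C(\eta+\lambda)^{-1}.\ee
The free inverse $R_\zeta^0$ has norm $1/\eta$. So (\ref{res}) follows from a Neumann series if $\eta\geq C_1\lambda$, with $C_1$ large.

Otherwise $\zeta$ is within $C\lambda$ of $2$ or $-2$, say of $2$. We work on the support of $\chi$. Set $w(t)=\hat\varsigma_{\lambda t}(2)$, so that ${\rm Im}\,w=-\hat\Gamma_{\lambda t}(2)/2\leq-c$. The retarded inverse of $D-\zeta-\lambda w$ is
$$R'(t,s)=-i\one_{t>s}\exp\Big(-i\zeta(t-s)-i\lambda\int_s^tw\Big),\qquad|R'(t,s)|\leq e^{-c\lambda(t-s)}.$$
For $u>0$, the kernel $R'(t-u,s)-e^{2iu}R'(t,s)$ has norm at most $C\min(u,\lambda^{-1})$. Integrating against $\varsigma_{\lambda t}(u)$ and using dominated convergence, one gets $\lambda\|(\varsigma-w)R'\|=o(1)$.

By Propositions \ref{cav} and \ref{lin}, $\Sigma_R=\lambda(\varsigma+X)$ with $\|X\|\leq C$ and $\|X\|_{\rm w}\leq C\eps_1+o(1)$. The pointwise bound on $R'$ gives $\|R'XR'\|\leq C\lambda^{-2}\|X\|_{\rm w}$. Thus $Q=(\Sigma_R-\lambda w)R'$ satisfies $\|Q\|\leq C$ and $\|Q^2\|\leq C\eps_1+o(1)$. For small $\eps_1$, the identity $R_\zeta=R'(1+Q)(1-Q^2)^{-1}$ proves (\ref{res}).

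By causality $\Sigma_R=\chi\Sigma_R$, so that $R_\zeta-R_\zeta^0=R_\zeta\chi\Sigma_RR_\zeta^0$. From (\ref{Zrep}) and (\ref{res}),
$$\|Z-g_R\|\leq C\lambda\int_0^\infty\frac{\sqrt\eta\,d\eta}{\eta(\eta+\lambda)}\leq C\sqrt\lambda.$$
In Case (E), the resolvent identity gives in the same way $\|Z-Z'\|\leq C\lambda^{-1/2}\|\Sigma-\Sigma'\|$. Finally, $\|\Sigma-\Sigma'\|\leq C\lambda\|\Delta-\Delta'\|$.
\fpr

\begin{lemm}\label{constr} If $\Delta$ is a solution with $\|m-\bar m\|\leq\eps_1$, then for each $r$,
$$\|b*m^<\|=o(1),\qquad\sup_t|C_r^<(t,t)-\ell_r(m_t^<)|=o(1),$$
where the convolution acts on $u$. For two such solutions in Case (E), the differences of the expressions inside the norms are $o(1)\|m-m'\|$.
\end{lemm}

{\it Proof of Lemma \ref{constr}.} By (\ref{lang}), (\ref{defm}) and (\ref{sol}),
$$m^<=m_R(m^<+\Sigma^<)m_A,\qquad C_r^<=\sum_n\mathsf c_{r,n}\sum_{i+j=n-1}m_R^{i+1}(m^<+\Sigma^<)m_A^{j+1}.$$
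Dropping $\Sigma^<$ and replacing $m_R,m_A$ by $g_R,g_A$ costs $O(|U|)$. This holds for $\|\cdot\|$, and also in $L^\infty$, since one of the outer factors can be estimated in $L^\infty$.

Let $X$ be stationary, integrable, bounded and vanishing at infinity. The proof of Lemma \ref{freeze} bounds $XY-X*Y$ and $YX-X*Y$ by $o(1)(\|Y\|+\lambda^{-1}\|\partial Y\|)$, in both of these norms. Since $\|\partial m\|\leq C\lambda$, the first assertion follows.

For two solutions in Case (E), equation (\ref{sol}) and Propositions \ref{cav} and \ref{ret} give
\be\label{diff}\begin{gathered}\|\Delta-\Delta'\|\leq2\|m-m'\|,\qquad\|m_R-m_R'\|\leq C|U|\,\|m-m'\|,\\
\|\Sigma-\Sigma'\|+\|\partial(m-m')\|\leq C\lambda\|m-m'\|.\end{gathered}\ee
The same argument then applies to the differences.
\fpr

\subsection{Duhamel principle.}

\begin{lemm}\label{duh} Let $\Lambda_\tau$ and $\Lambda$ be uniformly bounded operators on $L^1(\R)$, with $\|e^{s\Lambda}\|\leq Ce^{-cs}$ and $\int\|\Lambda_\tau-\Lambda\|d\tau\leq C$. Suppose that $\lambda^{-1}\partial Y_t=\Lambda_{\lambda t}Y_t+X_t$ on an interval starting at $t_0$. Then, on this interval,
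$$\|Y\|\leq C\big(\|Y_{t_0}\|_1+\|X\|_{\rm w}\big).$$
If the interval is $\R$, $\Lambda_\tau=\Lambda$ and $\|Y\|<\infty$, then $\|Y\|\leq C\|X\|_{\rm w}$.
\end{lemm}

{\it Proof of Lemma \ref{duh}.} A bounded operator $M$ on $L^1$ is dominated by a positive operator with the same norm. Hence $\|MX\|\leq\|M\|\|X\|$ when $M$ acts on the variable $u$. Write $X=X'+X''$ and use $\tau$ as the time variable. Set $Y'_\tau=\int e^{s\Lambda}X'_{\tau-s}ds$, where $s\geq0$ and $\tau-s$ lies in the interval. Then $\|Y'\|\leq C\|X'\|$.

The difference $Y''=Y-Y'$ solves $\dot Y''=\Lambda_\tau Y''+(\Lambda_\tau-\Lambda)Y'+X''$. By Gronwall's lemma, the propagator of $\Lambda_\tau$ decays exponentially. Thus
$$\int\big(\|Y''_\tau\|_1+\|\dot Y''_\tau\|_1\big)d\tau\leq C\Big(\|Y_{t_0}\|_1+\|X'\|+\lambda\iint|X''|\Big).$$
Since $\|Y''\|\leq\|Y_{t_0}\|_1+\int\|\dot Y''_\tau\|_1d\tau$, the first estimate follows. On $\R$, the bounded solution is unique, and the same proof applies without the initial term.
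\fpr

\begin{prop}\label{stab} Let $\|Y\|+\|\partial Y\|<\infty$. In Case (T), assume that $Y_t=0$ for $t\leq0$. Then
$$\|Y\|\leq C\Big(\|\lambda^{-1}\partial Y-\Phi'Y\|_{\rm w}+\|b*Y\|+\sum_{r=0,1}\sup_t|\ell_r(Y_t)|\Big)+o(1)\lambda^{-1}\|\partial Y\|.$$
\end{prop}

{\it Proof of Proposition \ref{stab}.} Let $\mathsf S$ be the sum inside the parentheses. By Point iii) of Proposition \ref{lin},
\be\label{eqY}\lambda^{-1}\partial Y_t=-(\gamma^+_{\tau-\lambda u_-}+\gamma^-_{\tau-\lambda u_+}+\kappa b)*Y_t+\tilde K_\tau Y_t+X_t,\ee
where $\tilde K_\tau=K_\tau-e_0\ell_0-e_1\ell_1$ and $\|X\|_{\rm w}\leq C\mathsf S+o(1)\|Y\|_{\rm s}$. In Case (E), the operator in (\ref{eqY}) is $L_\infty$, and we conclude with Proposition \ref{gap} and Lemma \ref{duh}.

In Case (T), we localize in $\lambda u$. Fix $\eta>0$. For $n\in\mathbb Z$, set $\theta_n(u)=(1-|\lambda u/\eta-n|)_+$ and $Y^n=\theta_nY$. Then $\sum\theta_n=1$ and $\sum\|Y^n\|=\|Y\|$. Define
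$$\Lambda^0_\tau=L_\tau,\qquad\Lambda^n_\tau=-(\gamma^+_{\tau-\eta n_-}+\gamma^-_{\tau-\eta n_+}+\kappa b)*\qquad(n\neq0).$$
Multiplying (\ref{eqY}) by $\theta_n$, we obtain $\lambda^{-1}\partial Y^n=\Lambda^n_\tau Y^n+X^n$ for $t>0$. Besides $\theta_nX$, the source $X^n$ contains three errors, which we sum over $n$.

1. We replace $\lambda u$ by $\eta n$ in the indices of $\gamma^\pm$. Since $\tau\mapsto\gamma_\tau^\pm$ has bounded variation, this costs at most $C\eta\|Y\|$ for $\lambda\iint|\cdot|$.

2. We commute $\theta_n$ with the convolutions. Since $\sum_n|\theta_n(u)-\theta_n(u-v)|\leq C\min(1,\lambda|v|/\eta)$, this costs $o(1)\|Y\|$ at fixed $\eta$.

3. We keep $\tilde K$ only for $n=0$, where it acts on $Y^0$. This costs at most $2\|(1-\theta_0)\tilde KY\|+\|\tilde K(1-\theta_0)Y\|$. Each term of $K_\tau$ is a multiplication by a function vanishing at infinity, placed between two convolutions, with bounds uniform in $\tau$. The forms $\ell_r$ are given by functions vanishing at infinity. So this error is also $o(1)\|Y\|$.

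Thus $\sum_n\|X^n\|_{\rm w}\leq\|X\|_{\rm w}+(C\eta+o(1))\|Y\|$.

For $n=0$, Lemma \ref{duh} applies with $\Lambda=L_\infty$. For $n\neq0$, we apply it first for $0\leq\tau\leq\eta|n|$, with $\Lambda=-(\gamma_\infty^\pm+\kappa b)*$, and then for $\tau\geq\eta|n|$, with $\Lambda=-(\Gamma_\infty+\kappa b)*$. Both semigroups decay by Wiener's lemma, since ${\rm Re}\,\hat\gamma_\infty^\pm+\kappa\hat b\geq c/2$. Hence $\|Y^n\|\leq C\|X^n\|_{\rm w}$, with $C$ independent of $n$ and $\eta$. We sum over $n$, and choose $\eta$ and then $U$ small enough to absorb the terms containing $\|Y\|$.
\fpr

\subsection{Proof of Theorem \ref{kin}.}

We are in Case (T). We decrease $\eps_1$ if necessary, so that the ball of radius $2\eps_1$ around $\bar m$ is contained in $\mathcal D_1$.

{\it First step. A priori estimate.} Let $\Delta$ be a solution on $(-\infty,T]$, equal to $m_{f_0}$ on $(-\infty,0]$, with $\eps:=\|m-\bar m\|\leq\eps_1$. Set $Y=m^<-\bar m^<$. Then $\|\partial Y\|\leq C\lambda$, and $\eps\leq C\|Y\|+C|U|$ by Proposition \ref{ret}. From (\ref{sys}), (\ref{quad}) and Point i) of Proposition \ref{lin},
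$$\|\lambda^{-1}\partial Y-\Phi'Y\|_{\rm w}\leq C\eps^{3/2}+o(1).$$
Lemma \ref{constr} gives $\|b*Y\|=o(1)$. By Propositions \ref{cav} and \ref{ident},
$$\omega_t(\mathsf n_o)=2C_0^<(t,t)+O(|U|),\qquad\omega_t(\mathsf e_o)=2(q+1)q^{-1/2}C_1^<(t,t)+O(|U|).$$
The left hand sides are constant by (\ref{cons}). So are $\ell_0(N_\tau)$ and $\ell_1(N_\tau)$. Lemma \ref{constr} thus gives $\sup_t|\ell_r(Y_t)|=o(1)$ for $r=0,1$.

Proposition \ref{stab} now yields $\eps\leq C\eps^{3/2}+o(1)$. If $\eps_1$ is small, this implies, uniformly in $T$,
\be\label{apriori}\|m-\bar m\|=o(1).\ee

{\it Second step. Continuation.} Take such a solution and let $0<\eta\leq1$. Consider its hermitian extensions to $(-\infty,T+\eta]$ which belong to $\mathcal D_1$. They form a closed set, which contains the extension with $\Delta_t=m_T$ for $t>T$.

On this set, causality and the last identity of (\ref{dys}) give $\|m(\Delta)-m(\Delta')\|\leq C\eta\|\Delta-\Delta'\|$. They also give $\|m(\Delta)-\bar m\|\leq C\eta+o(1)$. The map $\Sigma$ and its Lipschitz constant are $O(\lambda)$. For small $\eta$, independent of $T$, the map $\Delta\mapsto m(\Delta)+\Sigma(\Delta)$ is therefore a contraction of this set. Its fixed point satisfies $\|m-\bar m\|\leq\eps_1$, hence (\ref{apriori}). Starting from $T=0$, we obtain a solution on $\R$ which satisfies (\ref{apriori}).

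{\it Third step.} By Lemma \ref{constr} and (\ref{apriori}), one has uniformly in $t\geq0$,
$$C_r^<(t,t)=\ell_r(N_{\lambda t})+o(1)=\int f_{\lambda t}\varphi_r\rho+o(1).$$
Proposition \ref{ident} and Point iii) of Proposition \ref{cav} prove the theorem for monomials. Their linear span is dense in $\mathfrak A$.
\fpr

\section{Approach to equilibrium.}

Theorem \ref{kin} shows that $\omega_t$ is close to equilibrium for large $t$. To prove convergence at fixed $U$, we classify the possible limits of the time translates of $m$. They are solutions in Case (E). For $\Delta\in\mathcal D_1$, set
$$\mathcal Q_t(\Delta)=\big(\langle\mathsf n_o[t,+]\rangle_\Delta,\ \langle\mathsf e_o[t,+]\rangle_\Delta\big),\qquad\mathcal Q^{\rm in}=\big(\omega_{f_0}(\mathsf n_o),\ \omega_{f_0}(\mathsf e_o)\big).$$

\subsection{Uniqueness of the solutions defined for all times.}

\begin{prop}\label{uniq} There is $\eps_2\in(0,\eps_1]$ such that, for small $U\neq0$, at most one solution in Case (E) satisfies $\|m-\bar m\|\leq\eps_2$ and $\mathcal Q_t=\mathcal Q^{\rm in}$ for all $t$.
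\end{prop}

{\it Proof of Proposition \ref{uniq}.} Take two such solutions and set $Y=m^<-m'^<$. By (\ref{diff}), $\|m-m'\|+\lambda^{-1}\|\partial Y\|\leq C\|Y\|$. Point ii) of Proposition \ref{cav} and (\ref{quad}) give
$$\|\lambda^{-1}\partial Y-\Phi'Y\|\leq C(\sqrt{\eps_2}+|U|)\|Y\|.$$
The two solutions have the same $\mathcal Q_t$. By Point iii) of Proposition \ref{cav}, their values of $C_r^<(t,t)$ differ by $O(|U|)\|Y\|$ for $r=0,1$. Lemma \ref{constr} then shows that $\|b*Y\|$, $\ell_0(Y_t)$ and $\ell_1(Y_t)$ are $o(1)\|Y\|$. Proposition \ref{stab} gives $\|Y\|\leq(C\sqrt{\eps_2}+o(1))\|Y\|$. Hence $Y=0$ and $\Delta=\Delta'$.
\fpr

\subsection{Existence of a thermal solution.}

\begin{prop}\label{exist} For small $U\neq0$, there is a thermal solution $\Delta^{\rm eq}$ in Case (E) with $\mathcal Q_t=\mathcal Q^{\rm in}$ and
$$|\alpha-\alpha_0|+|\beta-\beta_0|+\|m(\Delta^{\rm eq})-\bar m\|\leq C|U|.$$
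\end{prop}

{\it Proof of Proposition \ref{exist}.} Let $(\alpha,\beta)$ be near $(\alpha_0,\beta_0)$. Let $\Delta$ run over the stationary hermitian kernels in a closed ball around $\bar m$, small enough for Proposition \ref{ret} to apply. Then $Z=Z(\Delta)$ is stationary. Let $Z^\sharp$ be the hermitian thermal kernel with retarded part $Z$, that is,
$$\widehat{Z^{\sharp<}}=-2f_{\alpha\beta}\,{\rm Im}\,\hat Z=-\frac{2f_{\alpha\beta}}{1+iE}\Big({\rm Im}\,\hat Z+i\,{\rm Im}\big((\hat Z+\hat\Sigma_R)\hat Z\big)\Big).$$
The second form comes from $E\hat Z=1+(\hat Z+\hat\Sigma_R)\hat Z$. The function $f_{\alpha\beta}/(1+iE)$ belongs to $H^1(\R)$ and depends continuously on $(\alpha,\beta)$. It is thus the Fourier transform of an integrable function. By Proposition \ref{ret}, $\|Z^\sharp-m_{f_{\alpha\beta}}\|\leq C|U|$, and $\Delta\mapsto Z^\sharp$ has Lipschitz constant $O(|U|)$.

Hence $\Delta\mapsto Z^\sharp+\Sigma(\Delta)$ is a contraction of the ball. Its fixed point $\Delta_{\alpha\beta}$ is continuous in $(\alpha,\beta)$ and equals $m_{f_{\alpha\beta}}+O(|U|)$. By Lemma \ref{therm}, the iterates starting from $m_{f_{\alpha\beta}}$ are thermal, so $\Delta_{\alpha\beta}$ is thermal. The kernel $m(\Delta_{\alpha\beta})$ is then thermal with retarded part $Z$, so it equals $Z^\sharp$. Thus $\Delta_{\alpha\beta}$ is a solution.

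By Proposition \ref{cav}, the vector $\mathcal Q_t(\Delta_{\alpha\beta})$ is real and continuous in $(\alpha,\beta)$. It does not depend on $t$, and
$$\mathcal Q_t(\Delta_{\alpha\beta})=\mathcal Q^0(\alpha,\beta)+O(|U|),\qquad\mathcal Q^0(\alpha,\beta)=2\Big(\int f_{\alpha\beta}\rho,\ \int Ef_{\alpha\beta}\rho\Big).$$
The Jacobian matrix of $\mathcal Q^0$ is negative definite, and $\mathcal Q^{\rm in}=\mathcal Q^0(\alpha_0,\beta_0)+O(|U|)$. Brouwer's theorem provides $(\alpha,\beta)$, within $C|U|$ of $(\alpha_0,\beta_0)$, such that $\mathcal Q_t(\Delta_{\alpha\beta})=\mathcal Q^{\rm in}$.
\fpr

\subsection{Proof of Theorem \ref{main}.}

{\it Point i)} Fix a small $U\neq0$ and let $\Delta$ be the solution of Section 4.4. Let $t_n\to+\infty$, and translate both time variables by $t_n$. The translates of $m^\gtrless$ are uniformly Lipschitz. The translates of $m$ and $\Delta$ are dominated by a fixed integrable function of $t-s$. Along a subsequence, those of $m^\gtrless$ converge locally uniformly, and those of $\Delta$ converge weakly in $L^1_{\rm loc}$. Call the limits $m'$ and $\Delta'$.

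One has $\Delta'\in\mathcal D_1$. The equations $m_R=g_R+g_R(\Delta_R-g_R)m_R$ and $m^\gtrless=m_R\Delta^\gtrless m_A$ pass to the limit, so $m'=m(\Delta')$. The translates of $\chi$ tend to $1$. By (F) and dominated convergence, the translates of $\Sigma$ and $\langle F\rangle_\Delta$ tend to $\Sigma(\Delta')$ and $\langle F\rangle_{\Delta'}$, computed with $\chi=1$.

So $\Delta'$ is a solution in Case (E). By (\ref{apriori}), $\|m'-m_{f_\infty}\|\leq\eps_2$. By (\ref{cons}), $\mathcal Q_t(\Delta')=\mathcal Q^{\rm in}$. Propositions \ref{uniq} and \ref{exist} show that $\Delta'=\Delta^{\rm eq}$, whatever the sequence. By Proposition \ref{ident}, for every monomial $A$,
$$\lim_{t\to+\infty}\omega_t(A)=\langle A[0,+]\rangle_{\Delta^{\rm eq}}.$$
Point i) follows by density. The limit $\omega_\infty$ is a state, invariant under the dynamics and under the gauge group.

{\it Point ii)} Let $v$ be the real constant $C_0^<(t,t)$ associated with $\Delta^{\rm eq}$. Let $\mathcal U'_t$ be the group generated by $H'=H-Uv\mathcal N$. Passing to the limit in the second identity of Proposition \ref{ident}, we get, with the notation of Lemma \ref{therm},
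$$F_{A,B}(t)=\omega_\infty(\mathcal U'_t(A)B),\qquad t\in\R.$$
For $A=1$, that lemma gives $\omega_\infty(B^T)=\omega_\infty(B)$. The Hamiltonian is invariant under transposition, so $\mathcal U'_t(A)^T=\mathcal U'_{-t}(A^T)$. Therefore
$$F_{A^T,B^T}(-t)=\omega_\infty\big((B\,\mathcal U'_t(A))^T\big)=\omega_\infty(B\,\mathcal U'_t(A)).$$
Thus, if $A$ has charge $k$, the Fourier transform of $\omega_\infty(B\,\mathcal U'_t(A))$ is $e^{-\alpha k-\beta E}$ times that of $\omega_\infty(\mathcal U'_t(A)B)$.

The group generated by $\beta H'+\alpha\mathcal N$ maps $A$ to $e^{-is\alpha k}\mathcal U'_{\beta s}(A)$. The last relation is the KMS condition for this group at the value $1$, in its Fourier form (\cite{BR}, Section 5.3.1). It extends from monomials to $\mathfrak A$ by density. So $\omega_\infty$ is an equilibrium state with parameters $(\alpha-\beta Uv,\beta)$. The bound on the parameters comes from Proposition \ref{exist}, and the last assertion comes from (\ref{cons}).

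{\it Point iii)} Since $\omega_{f_0}(n_{o\uparrow}n_{o\downarrow})=(\int f_0\rho)^2$, the two functions have the same $f_\infty$ and the same $\mathcal Q^{\rm in}$. Choose $M_0$ large enough for both. They then lead to the same solution $\Delta^{\rm eq}$.
\fpr

\appendix
\section{Standard Grassmann estimates.}

We consider fields $\phi(\mathsf x)$, where $\mathsf x$ consists of a point of the contour and an index in a finite set. The index includes the presence or absence of a bar. A series
$$F=\sum_n\int F_n(d\mathsf x_1,\dots,d\mathsf x_n)\,\phi(\mathsf x_1)\cdots\phi(\mathsf x_n)$$
has antisymmetric complex measures as coefficients. Let $|F_n|$ be the total variation norm. Let $\|F_n\|$ be the infimum of the mass per unit time of the positive measures which dominate $F_n$ and are invariant under simultaneous translation of the times. Set
$$|F|_\sR=\sum_{n\geq0}\sR^n|F_n|,\qquad\|F\|_\sR=\sum_{n\geq1}\sR^n\|F_n\|.$$
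The first one is an algebra norm.

A covariance $\mathsf C$ has {\it determinant bound} $\sd$ if
$$\big|\det\big(\langle e_i,e'_j\rangle\,\mathsf C(\mathsf x_i,\mathsf x'_j)\big)_{i,j\leq n}\big|\leq\sd^{2n}$$
for all $n$, all points and all unit vectors $e_i,e'_j$. We use the following theorem of de Siqueira Pedra and Salmhofer \cite{PS}. Suppose that $\mathsf C$ is a finite sum of Gram kernels $\langle v_{\mathsf x},w_{\mathsf x'}\rangle$, each possibly multiplied by the indicator of a strict or non-strict total order relation between the two points. If the vectors in the $k$-th term have norms at most $\sd_k$, then $\sum_k\sd_k$ is a determinant bound.

Let $\E F(\phi)$ be the expectation of $F(\phi+\xi)$, where $\xi$ is Gaussian with covariance $\mathsf C$. Let $\E^T$ denote the truncated expectations, so that $\log\E e^F=\sum_{p\geq1}\E^T(F;\dots;F)/p!$. For even $F_2,\dots,F_p$, the tree formula (\cite{SW}, see also \cite{GK}) reads
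$$\E^T(F_1;\dots;F_p)=\sum_{\mathcal T}\int dP_{\mathcal T}(M)\ \E_{M\otimes\mathsf C}\prod_{\{i,j\}\in\mathcal T}\nabla_{ij}\ F_1(\phi^1)\cdots F_p(\phi^p)\Big|_{\phi^1=\dots=\phi^p=\phi}.$$
Here $\mathcal T$ runs over the trees on $\{1,\dots,p\}$. The operator $\nabla_{ij}$ contracts one field of $F_i$ with one field of $F_j$ by means of $\mathsf C$. The measure $P_{\mathcal T}$ is a probability on the nonnegative definite matrices with unit diagonal.

\begin{lemm}\label{tree} One has $\|\E F_1\|_\sR\leq\|F_1\|_{\sR+\sd}$ and, for $p\geq2$,
$$\|\E^T(F_1;\dots;F_p)\|_\sR\leq(p-2)!\,(C\|\mathsf C\|)^{p-1}\prod_{i=1}^p\|F_i\|_{\sR+\sd+2}.$$
Both bounds remain true if the norm $|\cdot|$ is used on the left hand side and for $F_1$.
\end{lemm}

{\it Proof of Lemma \ref{tree}.} A field which is not used by a line of $\mathcal T$ is either kept or integrated. The determinant bound gives it the weight $\sR+\sd$. When the dominating measures are joined along the lines of $\mathcal T$, their masses per unit time are multiplied, with a factor $C\|\mathsf C\|$ for each line. If $F_1$ has finite total variation, one gets the total variation of the result in the same way.

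The number of trees with degrees $d_i$ is $(p-2)!/\prod(d_i-1)!$. A term of degree $n$ of $F_i$ therefore receives the weight
$$\sum_{d=1}^n\frac{n!\,(\sR+\sd)^{n-d}}{(d-1)!\,(n-d)!}=n(\sR+\sd+1)^{n-1}\leq(\sR+\sd+2)^n.$$
\fpr

\end{document}
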